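\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\ga}{\boldsymbol{\gamma}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\eps}{\epsilon}

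\begin{document}

\title[Rational lines at the square-root barrier]{On rational lines on diagonal cubic hypersurfaces at the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational lines on the hypersurface $\sum_{i=1}^sc_iz_i^3=0$ when $s=12$, where square-root cancellation on the minor arcs no longer suffices. With eleven coefficients fixed arbitrarily, we prove the Hardy--Littlewood formula for almost all values of the twelfth, at heights up to any fixed power of it. For $s\geq13$ and all non-zero coefficients, we prove the Manin--Peyre formula for the variety of lines, and the Hardy--Littlewood formula with an error term that is best possible when $s\geq17$. Earlier work required $s\geq18$. The main tool is a weighted decoupling inequality.
\end{abstract}

\maketitle

\section{Introduction}

The quantitative study of rational lines on diagonal cubic hypersurfaces goes back to Parsell \cite{Par00}. Let $c_1,\ldots,c_s$ be non-zero integers. The line $\bx+t\by$ lies on the hypersurface
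\begin{equation}\label{hyp}
c_1z_1^3+\cdots+c_sz_s^3=0
\end{equation}
precisely when
\begin{equation}\label{sys}
\sum_{i=1}^sc_ix_i^{3-j}y_i^j=0\qquad(0\leq j\leq3).
\end{equation}
Write $N_s(X)$ for the number of integral solutions of \eqref{sys} in $[-X,X]^{2s}$. The circle method predicts that $N_s(X)\sim\sigma X^{2s-12}$, where $\sigma$ is the product of local densities defined in section \ref{sec2}. This was proved for $s\geq29$ by Parsell \cite{Par12}, for $s\geq21$ by Zhao \cite{Zhao}, for $s\geq19$ by Yeon \cite{Yeon}, and for $s\geq18$ by Parsell and Yeon \cite{PY}.

The underlying exponential sums have about $X^2$ terms, so square-root cancellation bounds the minor arcs only by $X^s$. At $s=12$ this is the size of the main term. Our main result treats this critical case by averaging over one coefficient. Fix $c_1,\ldots,c_{11}$, and write $N_{12}(X;c)$ and $\sigma_c$ for $N_{12}(X)$ and $\sigma$ when $c_{12}=c$. The sign of $c$ is immaterial.

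\begin{theorem}\label{thm1}
For any non-zero integers $c_1,\ldots,c_{11}$, one has
\begin{equation}\label{main}
\sum_{1\leq c\leq X^{1/14}}c^{2/3}\bigl|N_{12}(X;c)-\sigma_cX^{12}\bigr|^2\ll X^{24+\eps}.
\end{equation}
Moreover, one has $c^{-2/3-\eps}\ll\sigma_c\ll c^{-2/3+\eps}$.
\end{theorem}

\begin{corollary}\label{cor}
Fix $\omega>14$ and $0<\eta<1/9$. For all but $O(A^{2/3+3\eta+\eps})$ positive integers $c\leq A$, one has
\[
N_{12}(X;c)=\sigma_cX^{12}\bigl(1+O(A^{-\eta})\bigr)
\]
simultaneously for all $X$ with $A^{14}\leq X\leq A^{\omega}$.
\end{corollary}

Thus an average over an arbitrarily small power of $X$ suffices. The formula cannot hold for all coefficients. Indeed, we show in section \ref{sec2} that
\begin{equation}\label{fermat}
N_{12}(X)\geq(\sigma+4^6+o(1))X^{12}\qquad\text{when }c_1=\cdots=c_{12}=1.
\end{equation}
In particular, the exponent $24$ in \eqref{main} is best possible. We stress that we do not obtain an asymptotic formula as $X\to\infty$ for any single form in twelve variables.

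With one more variable no averaging is needed, and we can be precise about the error term.

\begin{theorem}\label{thm2}
For $s\geq13$ and all non-zero $c_1,\ldots,c_s$, one has $\sigma>0$ and
\[
N_s(X)=\sigma X^{2s-12}+O\bigl(X^{2s-13}+X^{7s/4-9+\eps}\bigr).
\]
\end{theorem}

For $s\geq17$ the error is $O(X^{2s-13})$. This cannot be improved, because $N_s(X)$ is constant between consecutive integers. Hence the unspecified power savings in \cite{PY,Yeon} are replaced by the optimal one. For $s=16$ the error term is optimal up to $X^\eps$, and for $13\leq s\leq15$ we make no such claim.

One may also count the lines themselves, rather than their bases. The Fano variety $\mathcal F$ of lines on \eqref{hyp} is smooth and geometrically irreducible when $s\geq13$. Its Picard group is generated by the Pl\"ucker class, and its anticanonical class is $s-6$ times this generator (see \cite{DM}). The height $\mathrm{ht}(\ell)$ of a rational line is the covolume of the corresponding primitive rank two lattice in $\Z^s$. Let $U\subset\mathcal F$ be the dense open set on which $x_iy_j-x_jy_i\neq0$ for all $i\neq j$.

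\begin{theorem}\label{thm3}
For $s\geq13$, one has
\[
\#\{\ell\in U(\Q):\mathrm{ht}(\ell)\leq B\}\sim\frac{\tau}{s-6}B^{s-6},
\]
where $\tau>0$ is the Tamagawa number of $\mathcal F$ attached to the height $\mathrm{ht}^{s-6}$.
\end{theorem}

This is the formula conjectured by Manin and Peyre \cite{Pey}. A closed subset has to be removed in general: if $c_1=-c_2$, then $\gg B^{s-5}$ lines of height at most $B$ pass through $(1,1,0,\ldots,0)$.

Averaging over the coefficients of a diagonal equation appears in work of Br\"udern and Dietmann \cite{BD}. Wooley \cite{Woo} passed the square-root barrier for lines through a given point of an affine diagonal hypersurface, by a method that relies on the inhomogeneity of that problem.

Throughout, statements involving $\eps$ hold for every $\eps>0$. Implicit constants may depend on $\eps$, on $s$, on the fixed coefficients, and on other parameters declared fixed. We write $e(\theta)=e^{2\pi i\theta}$ and $\T=\R/\Z$. We use $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the distance to the nearest integer point.

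\section{Preliminary}\label{sec2}

We reduce Theorems \ref{thm1} and \ref{thm2} to two lemmas. For $\bv=(x,y)$, put $\nu(\bv)=(x^3,x^2y,xy^2,y^3)$, and identify $\al\in\R^4$ with the binary cubic form $\al(\bv)=\al\cdot\nu(\bv)$. A rectangle means a product of two bounded intervals. For a rectangle $\cR$, define
\[
F(\al;\cR)=\sum_{\bv\in\cR\cap\Z^2}e(\al(\bv)),\qquad
\cI(\ga;\cR)=\int_{\cR}e(\ga(\bv))\,d\bv,
\]
and abbreviate $F(\al;[-Z,Z]^2)$ to $F(\al;Z)$. Put
\[
S(q,\ba)=\sum_{\bv\bmod q}e(\ba(\bv)/q),\qquad
S(q)=\sum_{\substack{\ba\bmod q\\(q,\ba)=1}}\prod_{i=1}^sq^{-2}S(q,c_i\ba).
\]
Given a product $\cB=\cB_1\times\cdots\times\cB_s$ of rectangles in $[-1,1]^2$, let
\[
\fS=\sum_{q=1}^\infty S(q),\qquad
\fJ(\cB)=\int_{\R^4}\prod_{i=1}^s\cI(c_i\ga;\cB_i)\,d\ga.
\]
We write $\fJ=\fJ([-1,1]^{2s})$ and $\sigma=\fS\fJ$. With $F_i(\al)=F(c_i\al;X\cB_i)$, the number of integral solutions of \eqref{sys} with $(x_i,y_i)\in X\cB_i$ for all $i$ is
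\[
N(X\cB)=\int_{\T^4}F_1(\al)\cdots F_s(\al)\,d\al.
\]

We take $X$ large and work in two settings.
\begin{itemize}
\item[(I)] Here $s=12$, the coefficients $c_1,\ldots,c_{11}$ are fixed, and $c_{12}=c\in[A,2A)$ with $1\leq A\leq X^{1/14}$. We take $\cB_i=[-1,1]^2$ for $i\leq11$ and $X\cB_{12}=[-Y,Y]^2$, where
\[
Y=X\min\{1,(C_0/A)^{1/3}\},\qquad C_0=|c_1|+\cdots+|c_{11}|.
\]
\item[(II)] Here $s\geq13$, all coefficients are fixed, and $\cB$ is arbitrary. All estimates are uniform in $\cB$.
\end{itemize}
In setting (I), the equations \eqref{sys} with $j=0,3$ force $|x_{12}|,|y_{12}|\leq Y$ for every solution in $[-X,X]^{24}$. Hence $N(X\cB)=N_{12}(X;c)$.

Define
\[
H_X(\al)=\min_{q\in\mathbb N}\max\{q,X^3\|q\al\|\},\qquad Q=X^{3/4}.
\]
The major arcs are $\fM=\{\al\in\T^4:H_X(\al)\leq Q\}$, and $\fm=\T^4\setminus\fM$. Thus $\fM$ is the disjoint union of the sets $|q\al-\ba|\leq QX^{-3}$, with $q\leq Q$ and $\ba\bmod q$ satisfying $(q,\ba)=1$. Its measure is $O(Q^5X^{-12})$.

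\begin{lemma}\label{major}
In both settings $\fS$ and $\fJ(\cB)$ converge absolutely, and $\fS,\fJ>0$. In setting \textup{(I)}, one has $c^{-2/3-\eps}\ll\sigma_c\ll c^{-2/3+\eps}$ and
\[
\int_{\fM}F_1\cdots F_{12}\,d\al=\sigma_cX^{12}+O(X^{12-1/8+\eps}).
\]
In setting \textup{(II)}, one has
\[
\int_{\fM}F_1\cdots F_s\,d\al=\fS\fJ(\cB)X^{2s-12}+O(X^{2s-13}+X^{7s/4-9}).
\]
\end{lemma}

\begin{lemma}\label{minor}
In settings \textup{(I)} and \textup{(II)} respectively, one has
\[
\sum_{A\leq c<2A}\biggl|\int_{\fm}F_1\cdots F_{12}\,d\al\biggr|^2\ll A^{-2/3}X^{24+\eps},\qquad
\int_{\fm}F_1\cdots F_s\,d\al\ll X^{7s/4-9+\eps}.
\]
\end{lemma}

Theorem \ref{thm1} follows on summing over $A=1,2,4,\ldots$, since the errors from Lemma \ref{major} contribute $O(X^{5/42+24-1/4+\eps})$ to \eqref{main}. In setting (II) we obtain
\begin{equation}\label{boxes}
N(X\cB)=\fS\fJ(\cB)X^{2s-12}+O(X^{2s-13}+X^{7s/4-9+\eps}),
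\end{equation}
which contains Theorem \ref{thm2}.

To deduce Corollary \ref{cor}, let $A^{14}\leq X\leq A^\omega$. By Theorem \ref{thm1}, the number of $c\leq A$ with $|N_{12}(X;c)-\sigma_cX^{12}|>A^{-\eta}\sigma_cX^{12}$ is $O(A^{2/3+2\eta+\eps})$. Apply this at $O(A^{\eta+\eps})$ values of $X$, running from $A^{14}$ to $A^\omega$ with consecutive ratios at most $1+A^{-\eta}$. The remaining values of $X$ are covered by the monotonicity of $N_{12}(X;c)$.

To deduce \eqref{fermat}, note that $F=F(\al;X)$ is real and $\int_{\T^4}F^2\,d\al\sim4X^2$. The major arcs contribute $O(Q^5X^{-8})$ to this integral. H\"older's inequality gives $\int_{\fm}F^{12}\,d\al\geq(4^6+o(1))X^{12}$, and we apply Lemma \ref{major} with $A=1$.

We now describe the idea behind Lemma \ref{minor}. By duality, we must bound $\sum_c\lambda_cF(c\al;Y)$ in $L^{12}(\fm)$. The frequencies $c\nu(\bv)$ lie on the cone over the twisted cubic. Ordinary decoupling reduces matters to the $L^{12}$ norm of $\sum_c\lambda_ce(c\theta)$, which can exceed its $L^2$ norm by a factor $A^{5/12}$. Any loss of $A^{1/6}$ or more would be fatal. In section \ref{sec3} we prove a weighted inequality which avoids this loss wherever the values $\al(\bv)$ are equidistributed modulo $1$ at scale $1/A$. The estimates of section \ref{sec4} supply this equidistribution on $\fm$. The two lemmas are proved in sections \ref{sec5} and \ref{sec6}, and Theorem \ref{thm3} in section \ref{sec7}.

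\section{Weighted decoupling argument}\label{sec3}

We use the theorem of Bourgain, Demeter and Guth \cite{BDG}. For the formulation in terms of Fourier supports, see \cite{GLYZ}.

\begin{theorem}\label{dec}
Let $K$ be a power of $2$. For $0\leq j<K$, let $h_j$ be a Schwartz function on $\R^3$ whose Fourier transform is supported within distance $K^{-3}$ of the arc $\{(t,t^2,t^3):j\leq Kt\leq j+1\}$. Then
\[
\Bigl\|\sum_jh_j\Bigr\|_{12}^2\ll K^\eps\sum_j\|h_j\|_{12}^2.
\]
\end{theorem}

The next lemma is a periodic variant, for our cone, of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{GIOW}. Related weighted forms appear in \cite{CLPY} for the moment curve and in \cite[section 3]{End} for the paraboloid. The passage from a curve to a cone in small steps follows Pramanik and Seeger \cite{PS}.

\begin{lemma}\label{weighted}
Let $A\geq1$, and let $\mathcal V$ be a non-empty set of primitive vectors $\bv\in\Z^2$ with $|\bv|\leq X$. For $\bv\in\mathcal V$, let
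\[
k_{\bv}(\theta)=\sum_{A\leq n\leq8A}a_{\bv,n}e(n\theta),
\]
and let $u_{\bv}:\T\to(0,\infty)$ satisfy
\begin{equation}\label{slow}
u_{\bv}(\theta+\xi)\leq(1+A|\xi|)^2u_{\bv}(\theta)\qquad(\theta,\xi\in\R).
\end{equation}
Then, with an implicit constant depending only on $\eps$, one has
\begin{equation}\label{wineq}
\int_{\T^4}\frac{\bigl|\sum_{\bv}k_{\bv}(\al(\bv))\bigr|^{12}}{\bigl(\sum_{\bv}u_{\bv}(\al(\bv))\bigr)^5}\,d\al
\ll X^\eps\sum_{\bv}\int_0^1\frac{|k_{\bv}(\theta)|^{12}}{u_{\bv}(\theta)^5}\,d\theta.
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be a power of $2$, large in terms of $\eps$, and put $\kappa=K^{-4}$. We first make three reductions, which together cost a factor $O_K((\log2X)^{12})$.

First, divide $\mathcal V$ into $O_K(\log2X)$ sets, each of which, after a rotation through a multiple of $\pi/2$, lies in a region
\[
P\leq x\leq(1+\kappa)P,\qquad|y|\leq x.
\]
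Such a rotation permutes the coordinates of $\nu(\bv)$ up to sign, and deleting terms from the denominator increases the left side of \eqref{wineq}. So we may assume that $\mathcal V$ lies in one such region.

Secondly, a smooth partition of unity in $n/A$ writes $k_{\bv}$ as a sum of $O_K(1)$ functions $k_{\bv}*\phi$. Each has frequencies in an interval $[A',(1+\kappa)A']$ independent of $\bv$, with $A'\asymp A$, and $\phi(\xi)\ll_KA(1+A|\xi|)^{-12}$. By H\"older's inequality and \eqref{slow},
\[
\frac{|k_{\bv}*\phi(\theta)|^{12}}{u_{\bv}(\theta)^5}\ll_K\int_\R\frac{|k_{\bv}(\theta-\xi)|^{12}}{u_{\bv}(\theta-\xi)^5}\,\frac{A\,d\xi}{(1+A|\xi|)^2}.
\]
On integrating over $\theta$, we see that we may assume all frequencies $n$ to lie in one such interval.

Thirdly, replace $u_{\bv}(\theta)$ by $\sup_\xi u_{\bv}(\theta+\xi)(1+\kappa A|\xi|)^{-2}$. This lies between $u_{\bv}(\theta)$ and $K^8u_{\bv}(\theta)$, and it satisfies \eqref{slow} with $\kappa A$ in place of $A$.

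For an interval $I=[t_0,t_0+l)$, put
\[
f_I(\al)=\sum_{y/x\in I}k_{\bv}(\al(\bv)),\qquad
g_I(\al)=\sum_{y/x\in I}u_{\bv}(\al(\bv)),\qquad
\Phi_I=|f_I|^{12}g_I^{-5},
\]
where $\bv=(x,y)$ runs over $\mathcal V$. Intervals containing no slope $y/x$ are ignored. Let $J$ run over the $K$ equal half-open parts of $I$. We claim that
\begin{equation}\label{step}
\int_{\T^4}\Phi_I\,d\al\leq C_\eps K^\eps\sum_J\int_{\T^4}\Phi_J\,d\al,
\end{equation}
where $C_\eps$ depends only on $\eps$.

For $\bz\in\R^3$, define a binary cubic form by
\[
\be_{\bz}(x,y)=\frac{x^3}{A'P^3}(z_1t+z_2t^2+z_3t^3),\qquad t=\frac{y/x-t_0}{l}.
\]
For fixed $\al$, the frequencies of the function $\bz\mapsto f_J(\al+\be_{\bz})$ are
\[
\frac{nx^3}{A'P^3}(t,t^2,t^3)=(t,t^2,t^3)+O(K^{-4}).
\]
Fix a non-zero Schwartz function $\psi$ whose Fourier transform is supported in $[-1/4,1/4]^3$. Theorem \ref{dec} applies to $h_J(\bz)=\psi(K^{-3}\bz)f_J(\al+\be_{\bz})$. Since $g_I=\sum_Jg_J$, that theorem and H\"older's inequality give
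\begin{equation}\label{holder}
\Bigl\|\sum_Jh_J\Bigr\|_{12}^{12}\ll K^\eps\Bigl(\sum_J\|h_J\|_{12}^2\Bigr)^6
\leq K^\eps g_I(\al)^5\sum_J\frac{\|h_J\|_{12}^{12}}{g_J(\al)^5}.
\end{equation}
When $y/x\in I$, we have $\kappa A|\be_{\bz}(\bv)|\leq K^{-3}|\bz|$. Put $m(\bz)=1+K^{-3}|\bz|$. Then $g_J(\al+\be_{\bz})/g_J(\al)$ lies between $m(\bz)^{-2}$ and $m(\bz)^2$, and the same holds for $g_I$. Hence \eqref{holder} yields
\begin{multline*}
\int_{\R^3}|\psi(K^{-3}\bz)|^{12}m(\bz)^{-10}\Phi_I(\al+\be_{\bz})\,d\bz\\
\ll K^\eps\sum_J\int_{\R^3}|\psi(K^{-3}\bz)|^{12}m(\bz)^{10}\Phi_J(\al+\be_{\bz})\,d\bz.
\end{multline*}
Integrating over $\al\in\T^4$ removes the shifts $\be_{\bz}$. The two remaining integrals over $\bz$ are fixed positive multiples of $K^9$. This proves \eqref{step}.

The slopes of distinct vectors of $\mathcal V$ differ by at least $X^{-2}$. Starting from $I=[-2,2)$, apply \eqref{step} a total of $r=\lceil\log(4X^2)/\log K\rceil$ times. Each final interval contains one slope, and contributes the corresponding term on the right of \eqref{wineq}. We may choose $K$ with $K^\eps\geq C_\eps$, and then $(C_\eps K^\eps)^r\ll_KX^{4\eps}$. This completes the proof.
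\end{proof}

Constant weights recover the ordinary decoupling inequality, which has the following consequences.

\begin{lemma}\label{twelve}
For a finite set $\mathcal A\subset\Z^2\setminus\{\mathbf0\}$, put $F_{\mathcal A}(\al)=\sum_{\bv\in\mathcal A}e(\al(\bv))$.
\begin{itemize}
\item[(i)] If $D\geq1$, and all $(x,y)\in\mathcal A$ satisfy $|x|,|y|\leq X$ and $\gcd(x,y)\geq D$, then $\|F_{\mathcal A}\|_{12}\ll X^{1+\eps}D^{-1/4}$.
\item[(ii)] If $1\leq X_1\leq X_2$, and all $(x,y)\in\mathcal A$ satisfy $1\leq|x|\leq X_1$ and $|y|\leq X_2$, then $\|F_{\mathcal A}\|_{12}\ll(X_1X_2)^{1/2+\eps}$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (ii), put $X=X_2$. Write the elements of $\mathcal A$ as $d\bv$ with $d\geq1$ and $\bv$ primitive, and consider those with $M\leq d<2M$. Let $k_{\bv}(\theta)=\sum_de(d^3\theta)$, summed over such $d$ with $d\bv\in\mathcal A$. Orthogonality and Hua's lemma \cite[Lemma 2.5]{Vau} give $\|k_{\bv}\|_8^8\ll M^{5+\eps}$, and so $\|k_{\bv}\|_{12}^2\ll M^{3/2+\eps}$.

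Apply Lemma \ref{weighted} to the non-zero $k_{\bv}$, with $A=M^3$ and $u_{\bv}=\|k_{\bv}\|_{12}^2$. If there are $V$ of them, this part of $F_{\mathcal A}$ has norm $O(X^\eps V^{1/2}M^{3/4})$. In the two cases we have $V\ll X^2M^{-2}$ and $V\ll X_1X_2M^{-2}$. Now sum over $M=2^jD$, taking $D=1$ in case (ii).
\end{proof}

\section{Estimates for exponential sums}\label{sec4}

We treat the complete sums and the oscillatory integrals together. Let $\Q_\infty=\R$, and let $\cI_\infty(\ga)=\cI(\ga;\cR)$ for any rectangle $\cR\subseteq[-1,1]^2$. For a prime $p$, extend $e(\cdot)$ to $\Q_p$ by means of the $p$-adic fractional part, and put $\cI_p(\ga)=\int_{\Z_p^2}e(\ga(\bv))\,d\bv$. Thus $\cI_p(\ba/p^h)=p^{-2h}S(p^h,\ba)$. In the next lemma, $|\cdot|$ refers to $\Q_p$, and $\langle\theta\rangle=\max\{1,|\theta|\}$.

\begin{lemma}\label{local}
Uniformly for $p\leq\infty$, one has
\[
\cI_p(\ga)\ll\langle\ga\rangle^{-1/3}\qquad\text{and}\qquad\int_{\Q_p^4}|\cI_p(\ga)|^9\,d\ga\ll1.
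\]
Moreover, $\cI_p(\ga)\ll p^{-1/2}$ when $p<\infty$ and $|\ga|=p$.
\end{lemma}

\begin{proof}
We have $\int|x|e(\theta x^3)\,dx\ll\langle\theta\rangle^{-1/2}$, where the integral is over a subinterval of $[-1,1]$ or over $\Z_p$. In the real case, integration by parts even gives the exponent $-2/3$. In the $p$-adic case, the set $|x|=p^{-j}$ always contributes at most $p^{-2j}$. It contributes $O(p^{-2j-1/2})$ if $|\theta|=p^{3j+1}$, by the bound for Gauss sums, and nothing if $|3\theta|\geq p^{3j+2}$. Summing over $j$ gives the assertion.

Substitute $y=tx$ in the region $|y|\leq|x|$, and argue symmetrically in its complement. We see that it suffices to prove the lemma for
\[
\mathcal U(\ga)=\int_{|t|\leq1}\langle\ga(1,t)\rangle^{-1/2}\,dt.
\]
A set of measure $\mu$ contains four points at mutual distances $\gg\mu$. By Lagrange interpolation, the set of $|t|\leq1$ with $|\ga(1,t)|\leq T$ therefore has measure $O((T/|\ga|)^{1/3})$. Summing over dyadic $T$ gives $\mathcal U(\ga)\ll\langle\ga\rangle^{-1/3}$. If $|\ga|=p$, then $p\ga(1,t)$ has at most three roots modulo $p$, whence $\mathcal U(\ga)\leq p^{-1/2}+3/p$.

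Given distinct $t_1,\ldots,t_9$, apply H\"older's inequality over the $126$ four-element subsets $E$ of $\{1,\ldots,9\}$. Each index lies in $56$ of them and each pair in $21$, so
\begin{align*}
\int_{\Q_p^4}\prod_{i=1}^9\langle\ga(1,t_i)\rangle^{-1/2}\,d\ga
&\leq\prod_E\biggl(\int_{\Q_p^4}\prod_{i\in E}\langle\ga(1,t_i)\rangle^{-9/8}\,d\ga\biggr)^{1/126}\\
&\ll\prod_{i<j}|t_i-t_j|^{-1/6}
\leq\sum_i\prod_{j\neq i}|t_i-t_j|^{-3/4}.
\end{align*}
Here we took the values $\ga(1,t_i)$ with $i\in E$ as new variables, the Jacobian being a Vandermonde determinant. The last expression has bounded integral over $|t_1|,\ldots,|t_9|\leq1$, and so $\int\mathcal U^9\,d\ga\ll1$.
\end{proof}

Let $w$ be the multiplicative function with $w(p)=p^{-1/2}$ and $w(p^h)=p^{-h/3}$ for $h\geq2$. Lemma \ref{local} and the Chinese remainder theorem give
\begin{gather}
q^{-2}S(q,c\ba)\ll q^\eps(q,c)^{1/2}w(q)\qquad((q,\ba)=1,\ c\neq0),\label{Ssup}\\
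\sum_{\ba\bmod q}|q^{-2}S(q,\ba)|^9\ll q^\eps.\label{Snine}
\end{gather}
On separating the squarefull part of $q$, one also finds that
\begin{equation}\label{wsum}
\sum_{R\leq q<2R}w(q)^m\ll R^\eps\bigl(R^{1-m/2}+R^{1/2-m/3}\bigr)\qquad(m\geq1).
\end{equation}

\begin{lemma}\label{approx}
Let $\cR\subseteq[-X,X]^2$ be a rectangle, and let $\al=\ba/q+\be$ with $\max\{q,qX^3|\be|\}\leq X/24$. Then
\[
F(\al;\cR)=q^{-2}S(q,\ba)\cI(\be;\cR)+O(Xq^{2/3+\eps}).
\]
\end{lemma}

\begin{proof}
We may assume that $(q,\ba)=1$. We first note that
\[
S(q,\ba,\bb):=\sum_{\bv\bmod q}e\bigl((\ba(\bv)+\bb\cdot\bv)/q\bigr)\ll q^{5/3+\eps}.
\]
It suffices to check this for $q=p^h$. One of $\ba(1,0)$, $\ba(0,1)$, $\ba(1,\pm1)$ is not divisible by $p$, or by $4$ if $p=2$. After a unimodular substitution this is the coefficient of $x^3$, and the sum over $x$ is $O(q^{2/3+\eps})$ by \cite[Theorem 7.1]{Vau}.

By orthogonality,
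\[
F(\al;\cR)=q^{-2}\sum_{-q/2<b_1,b_2\leq q/2}S(q,\ba,\bb)T(\bb),\qquad
T(\bb)=\sum_{\bv\in\cR}e\bigl(\be(\bv)-\bb\cdot\bv/q\bigr).
\]
The first partial derivatives of $\be(\bv)$ are at most $1/(4q)$ in modulus on $\cR$, and in each variable they are monotone on at most two pieces. Van der Corput's lemma \cite[Lemma 4.2]{Vau}, applied in each variable, gives $T(\mathbf0)=\cI(\be;\cR)+O(X)$.

Suppose that $b_1\neq0$. The Kusmin--Landau inequality shows that
\[
W(y):=\sum_xe(\be(x,y)-b_1x/q)\ll q/|b_1|,
\]
and likewise for the sum over any subinterval. Partial summation in $x$ then gives $W'(y)\ll1/|b_1|$. Sum over $y$, trivially if $b_2=0$ and by parts otherwise. This yields
\[
T(\bb)\ll Xq(1+|b_1|)^{-1}(1+|b_2|)^{-1}.
\]
By symmetry this holds for all $\bb\neq\mathbf0$, and the lemma follows on summing over $\bb$.
\end{proof}

\begin{lemma}\label{weyl}
For every rectangle $\cR\subseteq[-X,X]^2$, one has
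\[
F(\al;\cR)\ll X^{2+\eps}\bigl(X^{-1/4}+H_X(\al)^{-1/3}\bigr).
\]
\end{lemma}

\begin{proof}
If $H_X(\al)\leq X/24$, apply Lemmas \ref{local} and \ref{approx} with the reduced fraction $\ba/q$ that defines $H_X(\al)$. They give $F(\al;\cR)\ll X^{2+\eps}H_X(\al)^{-1/3}$. It therefore suffices to fix a small $\eta>0$, and to show for large $X$ that $|F(\al;\cR)|\geq X^{7/4+\eta}$ implies $H_X(\al)\leq X/24$.

Let $\al[\cdot,\cdot,\cdot]$ be the symmetric trilinear form with $\al[\bv,\bv,\bv]=6\al(\bv)$. Fix an integer $M$, large in terms of $\eta$. Let $\bp_1,\bp_2,\bp_3$ be non-zero vectors in $\{0,\ldots,M\}^2$, and put $\theta=\al[\bp_1,\bp_2,\bp_3]$. Only $O(X)$ cosets of $\Z\bp_i$ in $\Z^2$ meet $\cR$. Weyl differencing along $\bp_1$ and $\bp_2$, followed by summation along $\bp_3$, gives
\[
|F(\al;\cR)|^4\ll X^5\sum_{|h_1|,|h_2|\leq2X}\min\{X,\|h_1h_2\theta\|^{-1}\}
\ll X^{8+\eps}\Bigl(\frac1r+\frac1X+\frac r{X^3}\Bigr).
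\]
Here we used \cite[Lemma 2.2]{Vau}, and $b/r$ is a reduced fraction, supplied by Dirichlet's theorem, with $r\leq X^{2+3\eta}$ and $|r\theta-b|\leq X^{-2-3\eta}$. On putting $L=X^{1-3\eta}$, we conclude that
\begin{equation}\label{good}
r\leq L,\qquad|r\theta-b|\leq LX^{-3}.
\end{equation}

Suppose that $\theta_1+\theta_2=\theta_3$, and that each $\theta_i$ has an approximation $b_i/r_i$ as in \eqref{good}. Then
\[
r_1r_2r_3\,|b_1/r_1+b_2/r_2-b_3/r_3|\leq3L^3X^{-3}<1,
\]
so $b_1/r_1+b_2/r_2=b_3/r_3$. Thus $b/r$ is determined by $\theta$, and is additive in each $\bp_i$ within the stated range. Consequently there is a rational binary cubic form $\varrho$ such that $\varrho(1,j)$ is the approximation to $6\al(1,j)$ for $1\leq j\leq M$.

Let $q$ be the least common denominator of the coefficients of $\varrho$, and let $r_j$ be the denominator of $\varrho(1,j)$, so that $r_j\mid q$. By Lagrange interpolation, there is a positive integer $\Delta=\Delta(M)$ such that $q$ divides $\Delta$ times the least common multiple of any four of the $r_j$. Hence each prime power dividing $q$ divides all but at most three of the $\Delta r_j$, and $q^{M-3}\mid\prod_j\Delta r_j$. It follows that
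\[
q\ll L^{M/(M-3)}\leq LX^\eta\qquad\text{and}\qquad\prod_j(q/r_j)\ll q^3.
\]
So at least four indices $j$ satisfy $q/r_j\ll q^{3/(M-3)}\ll X^\eta$. For these, \eqref{good} gives $q|(6\al-\varrho)(1,j)|\ll LX^{\eta-3}$. Interpolating once more, we obtain $\|6q\al\|\ll LX^{\eta-3}$. Therefore $H_X(\al)\ll X^{1-2\eta}$, as required.
\end{proof}

\section{Proof of Lemma \ref{major}}\label{sec5}

Let $n$ be the number of fixed coefficients, so that $n=11$ in setting (I) and $n=s$ in setting (II). For $\al=\ba/q+\be\in\fM$, put
\[
F_i^*=X^2q^{-2}S(q,c_i\ba)\cI(c_iX^3\be;\cB_i),\qquad
\Psi=X^{-2}\max_{i\leq n}|F_i^*|,\qquad\mathcal E=q^{2/3+\eps}X^{-1}.
\]
Since $|c_i|Q\leq X/24$, Lemma \ref{approx} gives $F_i-F_i^*\ll X^2\mathcal E$ for all $i\leq s$. As $F_i,F_i^*\ll X^2$, we deduce that
\[
F_1\cdots F_s-F_1^*\cdots F_s^*\ll X^{2s}(\mathcal E\Psi^{n-1}+\mathcal E^n).
\]
By \eqref{Ssup}, we have $\Psi\ll q^\eps w(q)$. By \eqref{Snine} and Lemma \ref{local}, the integral of $\Psi^9$ over the arcs with denominator $q$ is $O(q^\eps X^{-12})$. Hence
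\begin{equation}\label{truncated}
X^{12-2s}\int_{\fM}F_1\cdots F_s\,d\al
=\sum_{q\leq Q}S(q)\int_{|\ga|\leq Q/q}\prod_{i=1}^s\cI(c_i\ga;\cB_i)\,d\ga+O(E),
\end{equation}
where
\[
E=X^{-1}\sum_{q\leq Q}q^{2/3+\eps}w(q)^{n-10}+Q^5X^{\eps-n/2}.
\]
By \eqref{wsum}, we have $E\ll X^{\eps-1/8}$ if $n=11$, $E\ll X^{\eps-7/8}$ if $n=13$, and $E\ll X^{-1}$ if $n\geq14$.

The same estimates show that
\begin{equation}\label{Sq}
S(q)\ll q^\eps w(q)^{n-9}\qquad\text{and}\qquad S(q)\ll q^\eps(q,c_s)^{1/2}w(q)^{s-9},
\end{equation}
and that
\[
\int_{|\ga|>T}\prod_{i=1}^s|\cI(c_i\ga;\cB_i)|\,d\ga\ll(1+T)^{-(n-9)/3}.
\]
So $\fS$ and $\fJ(\cB)$ converge absolutely. By \eqref{wsum}, the main term in \eqref{truncated} differs from $\fS\fJ(\cB)$ by
\[
\ll|c_s|^{1/2}\sum_{q=1}^\infty q^\eps w(q)^{s-9}\min\{1,q/Q\}^{(n-9)/3}\ll|c_s|^{1/2}Q^{1/2-(s-9)/3+\eps}.
\]
This is $O(X^{-1/8})$ in setting (I) and $O(X^{-(s-12)/4})$ in setting (II). All these errors are acceptable.

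It remains to examine the local densities. We have $\fS=\prod_p\chi_p$, where
\[
\chi_p=\sum_{h\geq0}S(p^h)=\int_{\Q_p^4}\prod_{i=1}^s\cI_p(c_i\ga)\,d\ga,
\]
and we put $\chi_\infty=\fJ$. For $p\leq\infty$, push forward Haar measure on the unit ball of $\Q_p^{22}$ by the map
\[
(\bv_1,\ldots,\bv_{11})\mapsto c_1\nu(\bv_1)+\cdots+c_{11}\nu(\bv_{11}).
\]
By Lemma \ref{local}, the resulting measure has an integrable Fourier transform. It therefore has a bounded continuous density $\rho_p\geq0$, and Fourier inversion gives
\begin{equation}\label{chi}
\chi_p=\int_{|\bv_{12}|,\ldots,|\bv_s|\leq1}\rho_p\Bigl(-\sum_{i=12}^sc_i\nu(\bv_i)\Bigr)\,d\bv_{12}\cdots d\bv_s.
\end{equation}

We claim that $\rho_p(\mathbf0)>0$. The map above is a submersion wherever two of the $\bv_i$ are linearly independent, as one sees by moving them to $(1,0)$ and $(0,1)$. By homogeneity and the implicit function theorem, it suffices to find a solution of \eqref{sys} over $\Q_p$ in the first eleven pairs of variables, with $\bx$ and $\by$ independent. The group $\Q_p^\times/\Q_p^{\times3}$ has order at most $9$, so the ratio of two of $c_1,\ldots,c_{11}$ is a cube. This gives a non-trivial zero $\bx$ of \eqref{hyp} supported on two coordinates. By Lewis's theorem \cite{Lew}, diagonal cubic forms in at least seven variables have non-trivial zeros over $\Q_p$. This gives a non-trivial zero $\by$ supported on the other nine coordinates, and the claim follows.

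Thus $\chi_p>0$ for all $p\leq\infty$, and so $\fS,\fJ>0$. Now consider setting (I). Since $\rho_\infty$ is supported in $[-C_0,C_0]^4$, the integrand in \eqref{chi} for $p=\infty$ vanishes outside $\cB_{12}$. Hence $\fJ(\cB)=\fJ$, and $\rho_\infty(\mathbf0)>0$ gives $\fJ\asymp c^{-2/3}$. For each prime $p$, restricting $\bv_{12}$ in \eqref{chi} to a small ball shows that $\chi_p\gg_p1$, uniformly in $c$. By \eqref{Sq}, we have $\chi_p=1+O(p^{-1/2})$ for all $p$, and $\chi_p=1+O(p^{-5/4})$ for $p\nmid c$. Therefore $c^{-\eps}\ll\fS\ll c^\eps$, and the proof is complete.\qed

\section{Proof of Lemma \ref{minor}}\label{sec6}

It is immediate from the definition of $H_X$ that
\begin{equation}\label{scale}
H_X(\al)\leq\max\{|m|,(X/Z)^3\}\,H_Z(m\al)\qquad(m\in\Z\setminus\{0\},\ 1\leq Z\leq X).
\end{equation}
The map $\al\mapsto m\al$ preserves measure on $\T^4$, so Lemma \ref{twelve}(i) gives $\|F_i\|_{12}\ll X^{1+\eps}$. In setting (II), Lemma \ref{weyl} and \eqref{scale} show that $F_i\ll X^{7/4+\eps}$ on $\fm$. By H\"older's inequality, the minor arcs then contribute $O(X^{12+7(s-12)/4+\eps})$, as asserted.

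For setting (I), we establish square-root cancellation in $c$ and $\bv$ simultaneously.

\begin{lemma}\label{key}
In setting \textup{(I)}, suppose that $\sum_{A\leq c<2A}|\lambda_c|^2=1$. Then
\[
\int_{\fm}\biggl|\sum_{A\leq c<2A}\lambda_cF(c\al;Y)\biggr|^{12}d\al\ll X^\eps Y^{12}.
\]
\end{lemma}

\begin{proof}
Put $k(\theta)=\sum_c\lambda_ce(c\theta)$. The sum in question is $\sum_{|\bv|\leq Y}k(\al(\bv))$. Since $\sum_c|\lambda_c|\ll A^{1/2}$, the term $\bv=\mathbf0$ is $O(A^{1/2})$. By Lemma \ref{twelve}(i), the terms with $\gcd(x,y)>A^2$ have $L^{12}$ norm
\[
\ll A^{1/2}Y^{1+\eps}(A^2)^{-1/4}=Y^{1+\eps}.
\]
The remaining terms add up to $\sum_{d\leq A^2}G_d(\al)$, where
\[
G_d(\al)=\sum_{\substack{|\bv|\leq Z\\\bv\text{ primitive}}}k(d^3\al(\bv)),\qquad Z=Y/d.
\]

Define
\[
u(\theta)=\int_\R|k(\theta+\xi)|^2\frac{A\,d\xi}{(1+A|\xi|)^2}.
\]
This function is positive and satisfies \eqref{slow}. We may write $k=k*\phi$ with $\phi(\xi)\ll A(1+A|\xi|)^{-2}$, so Cauchy's inequality gives $|k|^2\ll u$. Hence
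\[
\int_0^1|k|^{12}u^{-5}\,d\theta\ll\int_0^1|k|^2\,d\theta=1.
\]
Apply Lemma \ref{weighted} with $k_{\bv}=k$ and $u_{\bv}=u$, and replace $\al$ by $d^3\al$. We obtain
\begin{equation}\label{Gd}
\int_{\T^4}\frac{|G_d(\al)|^{12}}{g(\al)^5}\,d\al\ll Z^{2+\eps},\qquad\text{where}\quad g(\al)=\sum_{|\bv|\leq Z}u(d^3\al(\bv)).
\end{equation}
Here positivity allowed us to include the imprimitive vectors in $g$.

The function $u$ is a trigonometric polynomial of degree at most $A$, with coefficients at most $2$ in modulus. Therefore
\[
g(\al)\ll Z^2+\sum_{1\leq h\leq A}|F(hd^3\al;Z)|.
\]
Both $hd^3$ and $(X/Z)^3$ are at most $A^7$. For $\al\in\fm$, it follows from \eqref{scale} and $A\leq X^{1/14}$ that
\[
H_Z(hd^3\al)\geq X^{3/4}A^{-7}\geq A^3.
\]
Also $Z\geq XA^{-7/3}\geq A^4$. Lemma \ref{weyl} now gives $F(hd^3\al;Z)\ll Z^{2+\eps}/A$, and so $g\ll Z^{2+\eps}$ on $\fm$. By \eqref{Gd}, we conclude that $\|G_d\|_{L^{12}(\fm)}\ll X^\eps Y/d$. The lemma follows on summing over $d$.
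\end{proof}

Write $E(c)=\int_{\fm}F_1\cdots F_{12}\,d\al$. For $\lambda_c$ as in Lemma \ref{key}, H\"older's inequality gives
\[
\Bigl|\sum_c\lambda_cE(c)\Bigr|\leq\Bigl\|\sum_c\lambda_cF(c\al;Y)\Bigr\|_{L^{12}(\fm)}\prod_{i=1}^{11}\|F_i\|_{12}\ll X^{11+\eps}Y.
\]
By duality, $\sum_c|E(c)|^2\ll X^{22+\eps}Y^2\ll A^{-2/3}X^{24+\eps}$. This completes the proof of Lemma \ref{minor}.\qed

\section{Proof of Theorem \ref{thm3}}\label{sec7}

We count lattices by their reduced bases, in the spirit of Schmidt \cite{Sch}. Let $W$ be the variety of solutions of \eqref{sys} with $\bx\wedge\by\neq\mathbf0$. It is a $\mathrm{GL}_2$-torsor over $\mathcal F$, and hence is irreducible. As noted in section \ref{sec5}, the system \eqref{sys} is non-singular on $W$. Let $\mu_p$ be its Leray measure on $W(\Q_p)$, for $p\leq\infty$. Proper subvarieties have measure zero. By Fourier inversion, $\fJ(\cB)=\mu_\infty(\cB)$ for closed boxes on which $\bx\wedge\by$ does not vanish. Hence \eqref{boxes}, rescaling and approximation by boxes give
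\begin{equation}\label{equi}
\#(X\Omega\cap\Z^{2s})=(\fS\mu_\infty(\Omega)+o(1))X^{2s-12}
\end{equation}
for every relatively compact $\Omega\subset W(\R)$ whose boundary has measure zero.

We also need a bound for unbalanced boxes. For $1\leq X_1\leq X_2$, let $N^*(X_1,X_2)$ count the integral solutions lying over $U$ with $|\bx|\leq X_1$ and $|\by|\leq X_2$. We claim that
\begin{equation}\label{lop}
N^*(X_1,X_2)\ll(X_1X_2)^{s-6}(X_2/X_1)^{1/2}.
\end{equation}
Over $U$, at most one $x_i$ vanishes. If one does, we fix the corresponding $y_i$, and at least twelve pairs of variables remain. Lemma \ref{twelve}(ii) and H\"older's inequality therefore give
\[
N^*(X_1,X_2)\ll(X_1X_2)^{s-6+\eps}+X_2(X_1X_2)^{s-7+\eps}.
\]
This proves \eqref{lop} when $(X_2/X_1)^{s-6}>X_2^{1/5}$. Otherwise, apply \eqref{boxes} with $X=X_2$ and $\cB_i=[-X_1/X_2,X_1/X_2]\times[-1,1]$. A change of variables gives $\fJ(\cB)=(X_1/X_2)^{s-6}\fJ$, and the error term is $O(X_2^{2s-12-1/5})$. Both terms are then $O((X_1X_2)^{s-6})$, and the claim follows.

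Write $|\cdot|_2$ for the Euclidean norm, and let $\mathcal D$ be the set of points of $W(\R)$ over $U$ with
\[
|\bx|_2\leq|\by|_2,\qquad2|\bx\cdot\by|\leq|\bx|_2^2,\qquad|\bx\wedge\by|_2\leq1.
\]
On $\mathcal D$ we have $|\bx|_2|\by|_2\leq\frac32|\bx\wedge\by|_2$. So, for fixed $T\geq1$, the formula \eqref{equi} applies to the part of $\mathcal D$ with $|\bx|_2\geq1/T$.

Consider the other integral points of $B^{1/2}\mathcal D$. Each has $X_1/2<|\bx|_2\leq X_1$ for some power of two $X_1$ with $1\leq X_1\leq2B^{1/2}/T$. Put $X_2=6B/X_1$. The pairs $(\bx,\by+m\bx)$ with $0\leq m\leq X_2/(2X_1)$ are counted by $N^*(X_1,X_2)$, and each arises from at most two points of $B^{1/2}\mathcal D$. By \eqref{lop}, the number of these other points is
\[
\ll\sum_{X_1}B^{s-6}(X_1/X_2)^{1/2}\ll B^{s-6}/T.
\]

A rank two lattice has $O(1)$ bases satisfying the first two inequalities defining $\mathcal D$, and exactly four when these are strict. Let $B\to\infty$ and then $T\to\infty$. We find that the number of rank two lattices in $\Z^s$ of covolume at most $B$ spanning a line of $U$ is asymptotic to $\frac14\fS\mu_\infty(\mathcal D)B^{s-6}$. The sublattices of $\Z^2$, counted by index, have generating series $\zeta(z)\zeta(z-1)$. M\"obius inversion therefore gives
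\begin{equation}\label{count}
\#\{\ell\in U(\Q):\mathrm{ht}(\ell)\leq B\}\sim\frac{\fS\mu_\infty(\mathcal D)}{4\zeta(s-6)\zeta(s-7)}B^{s-6}.
\end{equation}

It remains to identify the constant. An element $g\in\mathrm{GL}_2$ multiplies the Leray form by $(\det g)^{s-6}$. Divide $\mu_p$ by the $(s-6)$th power of the local norm of $\bx\wedge\by$, using the Euclidean norm at infinity and the maximum norm elsewhere. The result is $\mathrm{GL}_2$-invariant, and its quotient by the Haar measure $|\det g|^{-2}dg$ is Peyre's measure on $\mathcal F(\Q_p)$. Let $\tau_p$ be the total mass of the latter, so that $\tau=\tau_\infty\prod_p(1-p^{-1})\tau_p$.

Since $\rho_p$ is bounded, the part of \eqref{chi} with $|\det(\bv_{12},\bv_{13})|\leq\delta$ tends to zero with $\delta$. The complementary region avoids the singular locus, so $\chi_p=\mu_p(W(\Q_p)\cap\Z_p^{2s})$. Integration along the fibres now gives
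\begin{align*}
\chi_p&=\tau_p\int_{M_2(\Z_p)}|\det g|^{s-8}\,dg=\tau_p\frac{(1-p^{-1})(1-p^{-2})}{(1-p^{6-s})(1-p^{7-s})},\\
\tfrac14\mu_\infty(\mathcal D)&=\tau_\infty\int_{\substack{\mathrm{GL}_2(\R)/\mathrm{GL}_2(\Z)\\|\det g|\leq1}}|\det g|^{s-8}\,dg=\tau_\infty\frac{\zeta(2)}{s-6}.
\end{align*}
Thus the constant in \eqref{count} equals $\tau/(s-6)$. It is positive because $\fS>0$ and $W(\R)\neq\emptyset$. This completes the proof of Theorem \ref{thm3}.\qed

\end{document}
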